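\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{A note on the curvature conditions preserved by the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which open, connected, pointwise curvature conditions are preserved by the Ricci flow on a closed manifold: exactly those that are invariant under Hamilton's ODE and Bianchi-convex. For convex conditions this is the converse of Hamilton's maximum principle. We also show that a convex condition which is not preserved can be lost and recovered any finite number of times. This applies to positive sectional curvature on every closed manifold of dimension at least four that carries it, and to negative sectional curvature from dimension three on.
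\end{abstract}

\section{Introduction}

Let $M$ be a closed manifold of dimension $n\ge2$, and let $g(t)$ be a smooth family of Riemannian metrics on $M$ evolving by the Ricci flow
\begin{equation}\label{rf}
\partial_t g=-2\Ric .
\end{equation}
We denote by $\cA$ the space of algebraic curvature tensors on $\RR^n$, with the inner product $\langle R,S\rangle=\sum R_{ijkl}S_{ijkl}$ and the sign convention in which $R_{1212}$ is a sectional curvature. An orthonormal frame identifies the curvature at a point with an element of $\cA$. If the frames move by $\partial_te_i=\Ric(e_i)$, they stay orthonormal, and (see \cite[Chapter 2]{Br})
\begin{equation}\label{pde}
\partial_tR=\Delta R+Q(R),\qquad
Q(R)_{ijkl}=\sum_{p,q}\big(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\big).
\end{equation}
Dropping the Laplacian gives Hamilton's ODE
\begin{equation}\label{ode}
\frac{dR}{dt}=Q(R).
\end{equation}

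By a \emph{curvature condition} we mean an open, connected, $O(n)$-invariant set $\cO\subset\cA$. A metric \emph{satisfies} $\cO$ if its curvature belongs to $\cO$ at every point. It \emph{violates} $\overline\cO$ if its curvature lies outside the closure of $\cO$ at some point. We call $\cO$ \emph{preserved on $M$} if every solution of \eqref{rf} on $M$ that satisfies $\cO$ initially does so for as long as it exists. We call $\cO$ \emph{ODE-invariant} if solutions of \eqref{ode} that start in $\cO$ stay there.

Preserved conditions underlie many applications of the flow. Examples are positive Ricci and sectional curvature in dimension three \cite{H1}, positive and $2$-positive curvature operator \cite{H2,BW2}, and positive isotropic curvature and its variants \cite{BS,Ng,Wi}. The standard tool for finding them is the following result of Hamilton \cite{H2}.

\begin{theorem}\label{hamilton}
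Let $\mathcal C\subset\cA$ be closed, convex, $O(n)$-invariant and invariant under \eqref{ode}. If the curvature of a Ricci flow on a closed manifold lies in $\mathcal C$ initially, then it lies in $\mathcal C$ at all later times.
\end{theorem}

Beitz \cite{Be} showed that convexity can be weakened to a property that she called Bianchi-convexity.

For reaction-diffusion systems, the converse of such a statement is classical \cite{CCS}, because the initial data can be chosen freely. A curvature tensor cannot be chosen freely. Its derivatives obey the Bianchi and Ricci identities, and it has to come from a metric that satisfies the condition on all of a closed manifold. Counterexamples to preservation have therefore been built one at a time, using symmetry. Noncompact ones are due to Ni \cite{Ni}. Positive sectional curvature can be lost on certain homogeneous spaces of dimensions $6,7,12,13$ and $24$ \cite{BW1,CW,GZ2}. Examples for positive Ricci curvature and for intermediate conditions appear in \cite{BW1,Ma,GZ1}. The result closest to ours is due to Bettiol and Krishnan \cite{BK}, who work with metrics of cohomogeneity one.

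\begin{theorem}\label{bk}
On $S^4$ and on $\mathbb{CP}^2$ there are metrics of positive sectional curvature that acquire negatively curved planes under the Ricci flow.
\end{theorem}

As far as we know, it has been open whether Theorem \ref{hamilton} has a converse, and even whether positive sectional curvature is preserved in dimension five, or on $S^n$ for $n\ge5$. We prove that if $M$ carries a metric satisfying $\cO$, then $\cO$ is preserved on $M$ if and only if it is ODE-invariant and Bianchi-convex (Theorem \ref{main}). We assume no convexity of $\cO$, no regularity of $\partial\cO$ and no symmetry of $M$. In particular, the answer does not depend on the manifold, and Theorem \ref{bk} holds on every closed positively curved manifold of dimension $n\ge4$.

The plan of the proof has a parallel in fluid mechanics. Building on \cite{CCFGL}, C\'ordoba, G\'omez-Serrano and Zlato\v{s} \cite{CGZ} constructed solutions of the Muskat problem that change stability regime more than once. They assemble the interface from blocks, each containing a point at the threshold of stability. The blocks are so far apart that each one alone decides in which direction its threshold is crossed. The datum is then pushed slightly to the stable side. Here the threshold is $\partial\cO$, and separation of scales replaces distance. A first derivative at a degenerate metric, followed by a perturbation, is also the mechanism of \cite{BK}. We join the scales with the logarithmic cutoff behind the flexibility lemma of Gromov and B\"ar--Hanke \cite{BH}. That lemma needs the condition to hold strictly at the center of the block, which is exactly where ours degenerates. The additional ingredient is a family of plane waves, which makes the Laplacian in \eqref{pde} harmless at the center and creates room for the gluing.

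Section \ref{SecODE} contains the computations with \eqref{ode} that motivate the main results. These are stated and proved in Section \ref{SecMain}. Section \ref{SecKahler} treats K\"ahler metrics, and Section \ref{SecDisc} collects some remarks and questions.

\section{Computations with Hamilton's ODE}\label{SecODE}

Many natural conditions fail to be ODE-invariant. Several of the failures below are familiar, and we include the computations for completeness.

\begin{proposition}\label{examples}
The following convex curvature conditions are not ODE-invariant.
\begin{enumerate}
\item[(a)] Negative sectional curvature, for $n\ge3$.
\item[(b)] $\Ric_k>0$, for $n\ge4$ and $1\le k\le n-2$. This means $\sum_{j=2}^{k+1}R_{1j1j}>0$ in every orthonormal frame, so $k=1$ is positive sectional curvature.
\item[(c)] Positivity of the sum of the $k$ smallest eigenvalues of $\Ric$, for $n\ge4$ and $1\le k\le n-1$.
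\item[(d)] Strict pointwise $\delta$-pinching, that is, $\sec(\pi)>\delta\sec(\pi')$ for all planes $\pi,\pi'$, for $n\ge4$ and $0<\delta\le\frac14$.
\item[(e)] Positive curvature operator of the second kind, that is, $-\sum R_{ikjl}h_{ij}h_{kl}>0$ for all symmetric traceless $h\neq0$, for $n\ge5$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we find $R\in\overline\cO$ and a linear functional $\ell$, nonnegative on $\overline\cO$, with $\ell(R)=0>\ell(Q(R))$. The solution of \eqref{ode} starting at $R$ then leaves $\overline\cO$, and so do those starting at nearby points of $\cO$.

We use two families of tensors. A tensor is \emph{diagonal} if its only nonzero components are $R_{ijij}=-R_{ijji}=K_{ij}$, $i\ne j$. With $K_{ii}=0$ and $r_i=\sum_jK_{ij}$, formula \eqref{pde} gives
\begin{equation}\label{diag}
Q(R)_{ijij}=2K_{ij}^2+2\sum_pK_{ip}K_{jp}\quad(i\neq j),\qquad \Ric(Q(R))_{ii}=2\sum_jK_{ij}r_j .
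\end{equation}
For the second family, let $\omega=e^1\wedge e^2+\dots+e^{2m-1}\wedge e^{2m}$ with $2m\le n$, and
\[
S_{ijkl}=2\omega_{ij}\omega_{kl}+\omega_{ik}\omega_{jl}-\omega_{il}\omega_{jk}.
\]
Then $S\in\cA$ and $S(X,Y,X,Y)=3\omega(X,Y)^2$. Evaluating the three sums in \eqref{pde}, we obtain
\[
Q(S)_{1212}=(8m+10)+0+4(m-1)=12m+6,\qquad Q(S)_{1j1j}=2+0-8=-6\quad(3\le j\le2m).
\]
All components of $S$ and $Q(S)$ with an index larger than $2m$ vanish.

(a) Take $R$ diagonal with $K_{12}=0$ and all other $K_{ij}=-1$, and take $\ell(R)=-R_{1212}$. Then $\ell(Q(R))=-2(n-2)$.

(b) Take $R=S$ with $m=2$, and $\ell(R)=\sum_{j=3}^{k+2}R_{1j1j}$. Then $\ell(Q(R))\le-6$.

(c) Choose $r_1<\dots<r_n$ with $r_1+\dots+r_k=0$. These numbers are realized by a diagonal tensor of the form $K_{ij}=a_i+a_j$. Let $\ell(R)=\sum_{i\le k}\Ric_{ii}$. Now add $\lambda$ to $K_{12}$ and $K_{3n}$, and subtract it from $K_{13}$ and $K_{2n}$. The $r_i$ do not change. By \eqref{diag}, $\ell(Q(R))$ changes by $2\lambda(r_2-r_3)$ if $k\ne2$, and by $2\lambda(r_2-r_3+r_1-r_n)$ if $k=2$. It is therefore negative for large $\lambda$.

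(d) Let $I$ be the tensor of constant curvature one. Expanding \eqref{pde} shows that, for $V\in\cA$ and $i\ne j$,
\[
Q(I+V)_{ijij}=2(n-1)+2\Ric(V)_{ii}+2\Ric(V)_{jj}+Q(V)_{ijij}.
\]
Take $R=I+\lambda S$ with $m=\lfloor n/2\rfloor-1$ and $1+3\lambda=1/\delta$, so that $\lambda\ge1$. Its sectional curvatures lie in $[1,1/\delta]$. For $\ell(R)=\delta^{-1}R_{n-1,n,n-1,n}-R_{1212}$ we get
\[
\ell(Q(R))=6\lambda\big(n-3-(2m+1)\lambda\big)<0,
\]
because $2m+1\ge n-2$.

(e) Take $R$ diagonal with $K_{ij}=(z_i-z_j)^2$, where $z=(1,-1,0,\dots,0)$. For traceless $h$,
\[
-\sum R_{ikjl}h_{ij}h_{kl}=\sum_{i\ne k}K_{ik}h_{ik}^2+2(h_{11}-h_{22})^2\ge0 .
\]
Let $\ell(R)$ be the left side for $h=\operatorname{diag}(\mu,\mu,-2,\dots,-2)$, where $\mu=n-2$. For distinct $p,q\ge3$, the components $1212$, $1p1p$, $2p2p$ and $pqpq$ of $Q(R)$ are $32+2\mu$, $10$, $10$ and $4$. Hence $\ell(Q(R))=-4\mu(\mu^2-4)<0$.
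\end{proof}

\section{Statement and proof of the main results}\label{SecMain}

Theorems \ref{main} and \ref{shifting} below follow from four lemmas. Since $\partial\cO$ may be irregular, we begin with some definitions.

A \emph{test function} at $R_0\in\partial\cO$ is a smooth function $F$ on a neighborhood of $R_0$ such that
\[
F(R_0)=0,\qquad\nabla F(R_0)\ne0,\qquad\{F>0\}\subset\cO .
\]
A \emph{Bianchi tuple} is an element $T=(T_1,\dots,T_n)$ of $\cA^n$ with $(T_i)_{jkab}+(T_j)_{kiab}+(T_k)_{ijab}=0$. We call $\cO$ \emph{Bianchi-convex} if
\[
\sum_i d^2F_{R_0}(T_i,T_i)\le0
\]
for every test function $F$ at a boundary point $R_0$ and every Bianchi tuple whose entries are orthogonal to $\nabla F(R_0)$. For domains with smooth boundary this is the notion of \cite{Be}.

Suppose that $\cO$ is convex. A supporting half-space at $R_0$ contains $\{F>0\}$, which determines it:
\begin{equation}\label{support}
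\cO\subset\{R:\langle\nabla F(R_0),R-R_0\rangle>0\}.
\end{equation}
Thus $F\le0$ on the bounding hyperplane, and $\cO$ is Bianchi-convex.

Part (a) of the first lemma is Bony's criterion \cite{Bo}. Part (b) is a version, for arbitrary open sets, of the maximum principles of \cite{H2,Be}.

\begin{lemma}\label{suff}
(a) $\cO$ is ODE-invariant if and only if $\langle\nabla F(R_0),Q(R_0)\rangle\ge0$ for every test function $F$ at every $R_0\in\partial\cO$.

(b) If $\cO$ is ODE-invariant and Bianchi-convex, then it is preserved on every closed manifold.
\end{lemma}

\begin{proof}
We may assume $\cO\ne\cA$. We work on a compact time interval, so that $Q$ has a Lipschitz constant $C$ on the bounded set of tensors involved.

(a) If the product is negative, the solution of \eqref{ode} with $R(0)=R_0\notin\cO$ lies in $\{F>0\}\subset\cO$ for small $t<0$. So $\cO$ is not ODE-invariant.

Conversely, let $R(t)$ solve \eqref{ode} and let $s(t)$ be its distance to $\cA\setminus\cO$. At a time when $s>0$, let $R_0$ be a nearest point and put $\nu=(R(t)-R_0)/s$. The function $s^2-|\cdot-R(t)|^2$ is a test function at $R_0$ with gradient $2s\nu$. Hence
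\begin{equation}\label{bony}
\langle\nu,Q(R(t))\rangle\ge\langle\nu,Q(R_0)\rangle-Cs\ge-Cs .
\end{equation}
The function $s$ is Lipschitz, and $s(t')\le|R(t')-R_0|$ with equality at $t'=t$. So $s'=\langle\nu,dR/dt\rangle\ge-Cs$ at almost every time when $s>0$. Therefore $s$ stays positive.

(b) Now let $s(t)$ be the minimum over $M$ of the distance from the curvature of $g(t)$ to $\cA\setminus\cO$. Fix a time when $s>0$ and a point $p$ attaining the minimum, and define $R_0$ and $\nu$ as before. By \eqref{pde} and \eqref{bony}, the previous argument applies once we show that $\langle\nu,\Delta R(p)\rangle\ge0$.

Let $\hat R(x)\in\cA$ be the curvature at $\exp_px$ in a radially parallel frame. The derivatives $T_i=\partial_i\hat R(0)=\nabla_iR(p)$ form a Bianchi tuple, which we also view as a linear map $T:\RR^n\to\cA$. Let $B$ be the Hessian of $\langle\nu,\hat R\rangle$ at $0$, so that $\operatorname{tr}B=\langle\nu,\Delta R(p)\rangle$. The open ball of radius $s$ about each $\hat R(x)$ lies in $\cO$. In particular,
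\[
s^2\le|\hat R(x)-R_0|^2=s^2+2s\langle\nu,Tx\rangle+|Tx|^2+sB(x,x)+O(|x|^3).
\]
It follows that every $T_i$ is orthogonal to $\nu$, and that $B\ge0$ on $\ker T$.

Let $L:\cA\to\RR^n$ be the Moore--Penrose inverse of $T$. Thus $TLT=T$, and $LT$ is the orthogonal projection onto $(\ker T)^\perp$. The same balls show that
\[
F(R_0+V)=s^2-|R_0+V-\hat R(LV)|^2=2s\langle\nu,V\rangle-|V-TLV|^2-sB(LV,LV)+O(|V|^3)
\]
is a test function at $R_0$. Bianchi-convexity gives
\[
0\ge\sum_id^2F_{R_0}(T_i,T_i)=-2s\operatorname{tr}\big(B|_{(\ker T)^\perp}\big).
\]
Hence $\operatorname{tr}B\ge0$.
\end{proof}

In the next two lemmas we assume that $\cO$ is not ODE-invariant or not Bianchi-convex. Then there are $R_0\in\partial\cO$, a test function $F$ at $R_0$, and a Bianchi tuple $T$ orthogonal to $\nu:=\nabla F(R_0)$, such that
\begin{equation}\label{kappa}
\kappa:=\sum_id^2F_{R_0}(T_i,T_i)-\langle\nu,Q(R_0)\rangle>0 .
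\end{equation}
In the first case we use Lemma \ref{suff}(a) and $T=0$. In the second we multiply an offending tuple by a large constant. We fix these objects and put $\mathcal H=\{E\in\cA:\langle\nu,E\rangle>0\}$. For each compact $\cE\subset\mathcal H$ there is $s_0>0$ such that
\begin{equation}\label{inward}
F(R+sE)>F(R)\qquad\text{if }|R-R_0|\le s_0,\quad E\in\cE,\quad0<s\le s_0 .
\end{equation}

We need three facts about metrics near the origin of $\RR^n$. Let $g_e$ be the Euclidean metric, and let $R[g](x)\in\cA$ denote the curvature of $g$ in the orthonormal frame $g^{-1/2}\partial_i$.

\medskip\noindent\emph{Linearization.} For a symmetric tensor field $h$ and $x\neq0$, put
\begin{gather*}
(\cL h)_{ijkl}=-\tfrac12\big(\partial_i\partial_kh_{jl}+\partial_j\partial_lh_{ik}-\partial_i\partial_lh_{jk}-\partial_j\partial_kh_{il}\big),\\
[h](x)=|x|^{-2}|h(x)|+|x|^{-1}|\partial h(x)|+|\partial^2h(x)| .
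\end{gather*}
The curvature has the form $A_1(g)\partial^2g+A_2(g)(\partial g,\partial g)$, with smooth coefficients and $A_1(g_e)\partial^2=\cL$. Hence, if $[h](x),[v](x)\le\Lambda$ and $|x|$ is small in terms of $\Lambda$, then at $x$
\begin{equation}\label{lin}
\big|R[g_e+h+v]-R[g_e+h]-\cL v\big|\le C_\Lambda|x|^2[v].
\end{equation}

\noindent\emph{Polynomials.} For $R\in\cA$ and a Bianchi tuple $T$, the usual terms of the expansion in normal coordinates are
\[
q(R)_{ij}=-\tfrac13\sum R_{ikjl}x_kx_l,\qquad c(T)_{ij}=-\tfrac16\sum(T_a)_{ikjl}x_ax_kx_l .
\]
They satisfy $\cL q(R)=R$ and $\cL c(T)=\sum x_aT_a$. By equivariance it is enough to check the component $1212$. One finds $(\cL q(R))_{1212}=R_{1212}$ and
\[
(\cL c(T))_{1212}=\tfrac12\sum_ax_a\big((T_a)_{1212}+(T_1)_{212a}+(T_2)_{121a}\big).
\]
The last two terms add up to the first, by the Bianchi identity.

\medskip\noindent\emph{Plane waves.} For $\xi\in\RR^n$ and a symmetric matrix $H$ we have $\cL\big(f(\xi\cdot x)H\big)=f''(\xi\cdot x)E(\xi,H)$, where $E(\xi,H)\in\cA$ and
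\[
\langle\nu,E(\xi,H)\rangle=-2\sum\nu_{ijkl}\xi_i\xi_kH_{jl}.
\]
A nonzero element of $\cA$ has a nonzero sectional curvature. So the matrix $\nu(\xi,\cdot,\xi,\cdot)$, which is polynomial in $\xi$, is nonzero for a dense set of $\xi$. We can therefore fix unit vectors $\xi_1,\dots,\xi_J$ and matrices $H_1,\dots,H_J$ such that the squares $(\xi_j\cdot x)^2$ span the quadratic forms and
\begin{equation}\label{waves}
\cL\big(f(\xi_j\cdot x)H_j\big)=f''(\xi_j\cdot x)E_j,\qquad\langle\nu,E_j\rangle=1 .
\end{equation}
The $\xi_j$ span $\RR^n$, so $\max_j|\xi_j\cdot x|\ge c_0|x|$ for some $c_0>0$.

\medskip
We can now build the block.

\begin{lemma}\label{block}
There is a smooth metric $g_0=g_e+q(R_0)+O(|x|^3)$ near the origin such that $R[g_0](0)=R_0$ and $F(R[g_0](x))>0$ for small $x\ne0$. Moreover, the tensor $D=(\Delta R+Q(R))(0)$ of this metric satisfies $\langle\nu,D\rangle<0$.
\end{lemma}

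\begin{proof}
For real parameters $a_j$, let
\[
g_0=g_e+q(R_0)+c(T)+\frac1{12}\sum_ja_j(\xi_j\cdot x)^4H_j,\qquad u=F(R[g_0]).
\]
By \eqref{lin}, $R[g_0](x)=R_0+\sum x_iT_i+O(|x|^2)$. Since the $T_i$ are orthogonal to $\nu$, both $u$ and $du$ vanish at $0$. By \eqref{lin} and \eqref{waves},
\[
u(x)=P(x)+\sum_ja_j(\xi_j\cdot x)^2+O(|x|^3),
\]
where the quadratic form $P$ does not depend on the $a_j$. We choose the $a_j$ so that $u(x)=\eps|x|^2+O(|x|^3)$ with $\eps=\kappa/(4n)$. Then $u>0$ for small $x\ne0$, and the chain rule gives
\begin{equation}\label{lap}
\frac\kappa2=\Big\langle\nu,\sum_i\partial_i^2R[g_0](0)\Big\rangle+\sum_id^2F_{R_0}(T_i,T_i).
\end{equation}

Since $\partial g_0(0)=0$, the Christoffel symbols and the connection forms $\theta_i\in\mathfrak{so}(n)$ of our frame vanish at the origin. Therefore
\[
\Delta R(0)=\sum_i\partial_i^2R[g_0](0)+\Big(\sum_i\partial_i\theta_i(0)\Big)\cdot R_0 .
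\]
The last term is tangent to the $O(n)$-orbit of $R_0$. This orbit does not meet $\cO$, so the restriction of $F$ to it has a maximum at $R_0$. The last term is thus orthogonal to $\nu$. Now \eqref{kappa} and \eqref{lap} give $\langle\nu,D\rangle=-\kappa/2$.
\end{proof}

The next lemma inserts the block into a given metric and then moves it off the threshold.

\begin{lemma}\label{glue}
Let $g$ be a metric on $M$ satisfying $\cO$, and let $x$ be normal coordinates at $p\in M$. For every small $r>0$ there is a smooth metric $\tilde g$ on $M$ with the following properties.
\begin{enumerate}
\item[(i)] $\tilde g=g_0$ near $p$, and $\tilde g=g$ outside $\{|x|<r\}$. Also $\|\tilde g-g\|_{C^1}\le Cr$, with $C$ independent of $r$.
\item[(ii)] The curvature of $\tilde g$ belongs to $\cO$ at every point other than $p$.
\item[(iii)] Let $\zeta$ be a cutoff supported in $\{|x|<r\}$ and equal to $1$ near $p$, and put $\tilde g_V=\tilde g+\zeta q(V)$ for $V\in\cA$. For each compact $\cE'\subset\mathcal H$ there is $\lambda_0>0$ such that $\tilde g_{\lambda E}$ satisfies $\cO$ whenever $E\in\cE'$ and $0<\lambda\le\lambda_0$.
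\end{enumerate}
\end{lemma}

\begin{proof}
We use two further small parameters, $\rho$ and $\eta$. The constants in Steps 1 and 2 do not depend on $r$, $\rho$ or $\eta$. Let $\cE_0$ be the convex hull of the $E_j$ and let $\cE\subset\mathcal H$ be a compact neighborhood of $\cE_0$. Take $s_0$ from \eqref{inward} and put $s=s_0/J$.

\medskip\noindent\emph{Step 1: moving away from the boundary.} Let $\chi$ be smooth, even, nondecreasing on $[0,\infty)$, equal to $0$ on $[0,1]$ and equal to $1$ on $[2,\infty)$. Define $f$ by $f''=\chi$ and $f(0)=f'(0)=0$. Then $|f'(y)|\le|y|\chi(y)$ and $|f(y)|\le y^2\chi(y)$. Put
\[
w(x)=s\rho^2\sum_jf(\xi_j\cdot x/\rho)H_j,\qquad\sigma(x)=\sum_j\chi(\xi_j\cdot x/\rho)\in[0,J].
\]
The tensor $w$ vanishes for $|x|\le\rho$, and
\begin{equation}\label{w}
[w]\le C\sigma,\qquad\cL w\in s\sigma\,\cE_0,\qquad\sigma\ge1\ \text{ for }|x|\ge2\rho/c_0 .
\end{equation}
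By \eqref{lin},
\[
R[g_0+w](x)=R[g_0](x)+s\sigma(x)\big(E(x)+O(|x|^2)\big),\qquad E(x)\in\cE_0 .
\]
By \eqref{inward} and Lemma \ref{block}, there is $r_0>0$, independent of $\rho$, such that
\begin{equation}\label{inner}
F(R[g_0+w](x))\ge F(R[g_0](x))>0\qquad\text{for }0<|x|\le r_0 .
\end{equation}

\noindent\emph{Step 2: joining the block to $g$.} Let $R_1=R[g](0)\in\cO$, and write
\[
g_0=g_e+q(R_0)+v_0,\qquad g=g_e+q(R_1)+v_1,\qquad[v_0]+[v_1]\le C|x| .
\]
Let $a:\RR\to[0,1]$ be smooth, with $a(\tau)=1$ for $\tau\le0$ and $a(\tau)=0$ for $\tau\ge\frac12$. The tensor $R_0+sE_1$ belongs to the open connected set $\cO$. So there is a smooth path $\gamma:\RR\to\cA$ with
\[
\gamma(\tau)=R_0+(1-a(\tau))sE_1\ \ (\tau\le\tfrac12),\qquad\gamma(\tau)\in\cO\ \ (\tau\ge\tfrac12),\qquad\gamma(\tau)=R_1\ \ (\tau\ge1).
\]
Define
\[
h_\tau=q(\gamma(\tau))+a(\tau)(v_0+w)+(1-a(\tau))v_1 .
\]
Then $g_e+h_\tau$ equals $g_0+w$ for $\tau\le0$ and equals $g$ for $\tau\ge1$. Also $[\partial_\tau^ih_\tau]\le C$ for $i=0,1,2$, and
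\[
\cL h_\tau=\gamma(\tau)+a(\tau)\cL w+O(|x|).
\]
When $|x|\ge2\rho/c_0$, \eqref{w} shows that $\gamma(\tau)+a(\tau)\cL w$ belongs to
\[
\mathcal Z=\{R_0+\lambda E:\ s\le\lambda\le s_0,\ E\in\cE_0\}\cup\gamma([\tfrac12,1]).
\]
By \eqref{inward}, $\mathcal Z$ is a compact subset of $\cO$. It does not depend on $r$, $\rho$ or $\eta$.

We now let $\tau$ vary slowly with the scale:
\[
\tau(x)=1+\eta\log(|x|/r),\qquad\rho=\tfrac12c_0re^{-1/\eta},\qquad\tilde g(x)=g_e+h_{\tau(x)}(x).
\]
This is a smooth tensor. It equals $g_0+w$ for $|x|\le re^{-1/\eta}$ and equals $g$ for $|x|\ge r$, so it extends to $M$. We have $|\partial^i\tau|\le C\eta|x|^{-i}$ for $i=1,2$. Hence $[\tilde g-g_e]\le C$, which gives (i) and shows that $\tilde g$ is a metric for small $r$. The same bound shows that the terms of $\cL\tilde g$ in which a derivative falls on $\tau$ are $O(\eta)$. By \eqref{lin},
\[
\operatorname{dist}(R[\tilde g](x),\mathcal Z)\le C(\eta+r)\qquad\text{for }re^{-1/\eta}\le|x|\le r .
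\]
We fix a small $\eta$. For all small $r\le r_0$, this estimate and \eqref{inner} prove (ii).

\medskip\noindent\emph{Step 3: leaving the threshold.} Near $p$ we have $\zeta=1$ and $\tilde g=g_0$, so \eqref{lin} gives
\[
R[\tilde g_{\lambda E}](x)=R[g_0](x)+\lambda\big(E+O(|x|^2)\big).
\]
Apply \eqref{inward} to a compact neighborhood of $\cE'$ in $\mathcal H$. It shows that $F(R[\tilde g_{\lambda E}])>F(R[g_0])\ge0$ on a fixed ball about $p$, for all $E\in\cE'$ and all small $\lambda>0$. Outside that ball, (iii) follows from (ii) by compactness.
\end{proof}

The last lemma is the known stability of the Ricci flow.

\begin{lemma}\label{stab}
Let $g(t)$, $t\in[0,\bar t\,]$, be a Ricci flow on a closed manifold, and let $g_k$ be smooth metrics that converge uniformly to $g(0)$. For large $k$, the flows $g_k(t)$ exist on $[0,\bar t\,]$. For each $t\in(0,\bar t\,]$, suitable pullbacks of $g_k(t)$ by diffeomorphisms converge smoothly to $g(t)$. If $g_k\to g(0)$ smoothly, then $g_k(t)\to g(t)$ smoothly on $M\times[0,\bar t\,]$.
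\end{lemma}

\begin{proof}
The last assertion is continuous dependence on smooth data; see \cite{BGI}. For the others, let $g(t)+h_k(t)$ be the Ricci--DeTurck flow of $g_k$ with background $g(t)$. It differs from $g_k(t)$ by diffeomorphisms. By \cite[Section 3]{BG}, which builds on \cite{Si}, it exists for a time independent of $k$ once $k$ is large, and it satisfies $|\nabla^jh_k(t)|\le C_jt^{-j/2}\|h_k(0)\|_{C^0}$ for every $j$. From any small positive time on, we use the last assertion.
\end{proof}

We can now state and prove the characterization.

\begin{theorem}\label{main}
Let $\cO$ be a curvature condition, and let $M$ be a closed manifold that carries a metric satisfying $\cO$. Then $\cO$ is preserved on $M$ if and only if it is ODE-invariant and Bianchi-convex. In particular, a convex $\cO$ is preserved on $M$ if and only if it is ODE-invariant.
\end{theorem}

\begin{proof}
Sufficiency is Lemma \ref{suff}(b). Suppose that one of the two properties fails, and take the metrics $\tilde g_V$ of Lemma \ref{glue}. For small $V\in\cA$ and small $t\ge0$, let $\Psi(t,V)$ be the curvature at $(p,t)$ of the flow starting at $\tilde g_V$. We compute it in the moving frame that starts from the coordinate frame. Then $\Psi(0,V)=R_0+V$, and $\partial_t\Psi(0,0)=D$ by \eqref{pde}. Both $\Psi$ and $\partial_t\Psi$ are continuous, by Lemma \ref{stab}.

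By Lemma \ref{block}, there is a closed ball $\cE'\subset\mathcal H$ centered at $-D$. As $t\to0^+$,
\[
E-\frac{\Psi(t,tE)-R_0}{t}=-\frac1t\int_0^t\partial_t\Psi(t',tE)\,dt'\longrightarrow-D
\]
uniformly in $E\in\cE'$. For small $t>0$ the left side is therefore a continuous map of $\cE'$ into itself. By Brouwer's theorem it has a fixed point $E$, and then $\Psi(t,tE)=R_0\notin\cO$. The initial metric $\tilde g_{tE}$ satisfies $\cO$ by Lemma \ref{glue}(iii). Hence $\cO$ is not preserved on $M$.
\end{proof}

For convex conditions the flow leaves the closure as well. Blocks of very different sizes act at different times, which gives the analogue of the stability shifts of \cite{CGZ}.

\begin{theorem}\label{shifting}
Let $\cO$ be a convex curvature condition that is not ODE-invariant, and let $g$ be a metric on a closed manifold $M$ satisfying $\cO$. Let $U\subset M$ be open and nonempty, $N\ge1$ and $\eps>0$. Then there are a smooth metric $g_N$, with $g_N=g$ outside $U$ and $\|g_N-g\|_{C^1}<\eps$, and times
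\[
0=t_0<t_1<\dots<t_{2N}<\eps,
\]
such that the Ricci flow starting at $g_N$ satisfies $\cO$ at $t_0,t_2,\dots,t_{2N}$ and violates $\overline\cO$ at $t_1,t_3,\dots,t_{2N-1}$.
\end{theorem}

\begin{proof}
We argue by induction, starting from $N=0$ and the metric $g$. Suppose that a metric $g'$ has the required properties for some $N\ge0$. Choose $t_*\in(0,\eps)$, with $t_*<t_1$ if $N\ge1$, so small that $g'(t_*)$ satisfies $\cO$.

Satisfying $\cO$ and violating $\overline\cO$ are open properties in $C^2$, and both are invariant under diffeomorphisms. By Lemma \ref{stab}, there is a $C^0$-neighborhood $\mathcal N$ of $g'$ with the following property. The flow of any smooth metric in $\mathcal N$ satisfies $\cO$ at $t_*,t_2,\dots,t_{2N}$ and violates $\overline\cO$ at $t_1,t_3,\dots,t_{2N-1}$.

Apply Lemma \ref{glue} to $g'$ at a point $p\in U$. Take $r$ so small that $\tilde g\in\mathcal N$, that $\tilde g=g$ outside $U$, and that $\|\tilde g-g\|_{C^1}<\eps$. Along the flow of $\tilde g$,
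\[
\langle\nu,R(p,t)-R_0\rangle=t\langle\nu,D\rangle+O(t^2)<0
\]
for small $t>0$. By \eqref{support}, this flow violates $\overline\cO$ at some time $t_{**}\in(0,t_*)$.

All these properties of $\tilde g$ persist for $\tilde g_{\lambda\nu}$ if $\lambda>0$ is small, by Lemma \ref{stab}. In addition, $\tilde g_{\lambda\nu}$ satisfies $\cO$ by Lemma \ref{glue}(iii). This metric, with the times $0<t_{**}<t_*<t_1<\dots<t_{2N}$, completes the induction.
\end{proof}

Combining this with Proposition \ref{examples} gives the following.

\begin{corollary}\label{cor}
None of the conditions (a)--(e) of Proposition \ref{examples} is preserved on any closed manifold that carries it. On every such manifold it can be lost and recovered any finite number of times. This includes positive sectional curvature, positive Ricci curvature and strict pointwise $\frac14$-pinching on $S^n$ for all $n\ge4$. It also includes negative sectional curvature on every closed hyperbolic manifold of dimension $n\ge3$.
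\end{corollary}

\section{The K\"ahler case}\label{SecKahler}

The Ricci flow keeps a K\"ahler metric K\"ahler, and $Q$ maps the space $\mathcal K$ of K\"ahler curvature tensors on $\mathbb C^m$ into itself. The construction above can be carried out with potentials.

\begin{theorem}\label{kahler}
Let $\cO\subset\mathcal K$ be open, convex and $U(m)$-invariant. Let $M$ be a compact complex manifold with a K\"ahler metric $g$ satisfying $\cO$. Then the K\"ahler--Ricci flow on $M$ preserves $\cO$ if and only if $\cO$ is ODE-invariant. If it is not, some metric in the K\"ahler class of $g$ satisfies $\cO$ and flows to a metric that violates $\overline\cO$.
\end{theorem}

\begin{proof}
The proof of Lemma \ref{suff} applies with unitary frames, and it gives sufficiency. For necessity we have \eqref{kappa} with $T=0$. We write local metrics as $g_{a\bar b}=\delta_{ab}+\partial_a\partial_{\bar b}h$, where $h$ is now a real function, and we set
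\[
(\cL h)_{a\bar bc\bar d}=-\partial_a\partial_{\bar b}\partial_c\partial_{\bar d}h,\qquad[h]=\sum_{i=0}^4|x|^{i-4}|\partial^ih|,\qquad q(R)=-\tfrac14\sum R_{a\bar bc\bar d}z_a\bar z_bz_c\bar z_d .
\]
Then \eqref{lin} and $\cL q(R)=R$ hold as before. The frame $g^{-1/2}\partial_a$ is unitary, and its connection forms take values in $\mathfrak u(m)$. In holomorphic normal coordinates, $g$ has a potential $|z|^2+q(R_1)+O(|z|^5)$.

For $\xi\cdot x=2\operatorname{Re}\sum\beta_az_a$ and $H\in\RR$,
\[
\cL\big(f(\xi\cdot x)H\big)_{a\bar bc\bar d}=-Hf^{(4)}(\xi\cdot x)\,\beta_a\bar\beta_b\beta_c\bar\beta_d .
\]
A nonzero $\nu\in\mathcal K$ has nonzero holomorphic sectional curvature in a dense set of directions. So \eqref{waves} holds, with real numbers $H_j$ and with $f^{(4)}$ in place of $f''$.

In Lemma \ref{block} we replace $(\xi_j\cdot x)^4/12$ by $(\xi_j\cdot x)^6/360$. In Lemma \ref{glue} we take $f^{(4)}=\chi$ with $f=0$ near $0$, and we replace $\rho^2$ by $\rho^4$ in the definition of $w$. Since $|f^{(i)}(y)|\le|y|^{4-i}\chi(y)$ for $i\le4$, we again have \eqref{w}. The bounds on $\partial^i\tau$ and $[\partial^i_\tau h_\tau]$ hold up to order four. Both proofs are otherwise unchanged. They modify a potential only inside a small ball, so the K\"ahler class stays the same.

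By \eqref{support}, the flow of $\tilde g$ violates $\overline\cO$ at small positive times. By smooth dependence on the data, the flow of $\tilde g_{\lambda\nu}$ also violates $\overline\cO$ at some time if $\lambda>0$ is small, and this initial metric satisfies $\cO$.
\end{proof}

\begin{corollary}
Let $m\ge2$. Negative bisectional curvature, negative holomorphic sectional curvature and positive holomorphic sectional curvature are not preserved by the K\"ahler--Ricci flow on any compact manifold that carries them.
\end{corollary}

\begin{proof}
Up to a positive constant (see \cite{Mo}),
\[
Q(R)_{1\bar11\bar1}=2\sum_{p,q}|R_{1\bar1p\bar q}|^2-\sum_{p,q}|R_{1\bar p1\bar q}|^2 .
\]
We give two tensors with $R_{1\bar11\bar1}=0$, listing their nonzero components up to symmetry. The first has $R_{1\bar12\bar2}=-1$. Its bisectional curvature is $-|v_1w_2+v_2w_1|^2\le0$, and the expression above equals $2$. The second has $R_{1\bar12\bar2}=1$ and $R_{1\bar21\bar2}=2$. Its holomorphic sectional curvature is $8(\operatorname{Re}v_1\bar v_2)^2\ge0$, and the expression equals $-2$. As in Proposition \ref{examples}, the three conditions are not ODE-invariant, so Theorem \ref{kahler} applies.
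\end{proof}

Positive holomorphic sectional curvature along the flow on Hirzebruch manifolds was discussed earlier in \cite{YZ}.

\section{Further discussion}\label{SecDisc}

Theorem \ref{main} turns preservation into a question about $\cA$ alone, although that question may still be difficult. For instance, positive curvature operator of the second kind is preserved in dimension three \cite{FL}, and Corollary \ref{cor} shows that it is not preserved for $n\ge5$. Our computation gives no conclusion for $n=4$.

\begin{rem}
The excursions in Theorem \ref{shifting} are short, and we have no lower bound on how far the curvature moves from $\overline\cO$. They do not obstruct convergence. For example, the $\frac14$-pinched metrics of Corollary \ref{cor} still become round after rescaling, by \cite{BS}.
\end{rem}

Larger excursions do occur on other manifolds. In the example of \cite{BW1}, positive sectional curvature evolves into Ricci curvature of mixed sign. This cannot be detected by a single time derivative, and our method does not answer the following.

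\begin{question}
For which $n\ge4$ is there a metric of positive sectional curvature on $S^n$ that acquires a negative Ricci eigenvalue under the Ricci flow?
\end{question}

\end{document}
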